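# Hamilton decompositions of middle levels graphs and Kneser graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all but finitely many connected Kneser graphs and bipartite Kneser graphs decompose into Hamilton cycles and at most one perfect matching. This includes all large middle levels graphs, and it proves the conjecture of Meredith–Lloyd and Biggs for all large odd graphs. For these two families, even two edge-disjoint Hamilton cycles were not known in general. The result follows from a local criterion for Hamilton decomposability, which assumes neither expansion nor any relation between the degree and the number of vertices.

## 1. Introduction

Let $n\ge 2k+1$. The *Kneser graph* $K(n,k)$ has the $k$-subsets of $[n]$ as vertices, with disjoint sets adjacent. The *bipartite Kneser graph* $H(n,k)$ is the inclusion graph between $k$-sets and $(n-k)$-sets. The sparsest cases are the *odd graph* $O_k=K(2k+1,k)$ and the *middle levels graph* $M_k=H(2k+1,k)$.

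Mütze [12] proved that $M_k$ is Hamiltonian. Hamiltonicity was then proved for $H(n,k)$ by Mütze and Su [15], for $O_k$ by Mütze, Nummenpalo and Walczak [14], and for $K(n,k)$ by Merino, Mütze and Namrata [10]. The only exception is the Petersen graph.

A *Hamilton decomposition* of a $d$-regular graph partitions its edges into $\lfloor d/2\rfloor$ Hamilton cycles and, if $d$ is odd, a perfect matching. The conjecture that $O_k$ has one for $k\ge3$ goes back to Meredith and Lloyd [9] and Biggs [2]. The problem for $M_k$ appears in [4], and for all the graphs above in [10, §6]. For $O_k$ and $M_k$, even two edge-disjoint Hamilton cycles were not known in general [10, 13].

The best general results need much larger degrees. Kühn and Osthus [8] decompose regular robust expanders of linear degree, which for Kneser graphs requires $n=\Omega(k^2)$. Bradač and Janzer [3] find $\Omega(ds/(k+s))$ edge-disjoint Hamilton cycles in the $d$-regular graph $K(2k+s,k)$ when $s$ exceeds a large constant.

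**Theorem 1.** *There is $n_0$ such that $K(n,k)$ and $H(n,k)$ have Hamilton decompositions whenever $n\ge n_0$ and $1\le k<n/2$.*

In particular, all large Kneser graphs of even order are 1-factorizable, which answers Biggs's edge-colouring problem [1] for large odd graphs. Our $n_0$ is very large, and we do not settle the finitely many remaining cases.

Here is the general criterion. Suppose that each walk $w=(u',u,v,v')$ in a $d$-regular graph is assigned an odd number $\ell_w\in[3,\ell]$ and a random walk $\beta_w$ of length $\ell_w$ from $u'$ to $v'$, called its *route*. The walk $w$ may repeat vertices. The vertices of $\beta_w$ must be distinct, except that its ends may coincide. Write $\beta_{uv}$ for $\beta_w$ when $u'\in N(u)$ and $v'\in N(v)$ are chosen uniformly and independently.

The graph is *$(\ell,C,c)$-routable* if the routes can be chosen so that the following hold for all walks $w$, edges $uv$ and $e$, and vertices $x$. Sums run over ordered adjacent pairs.

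- **(R1)** $\Pr(x\in\beta_w)\le d^{-c}$ if $x$ is not an end of $w$.
- **(R2)** $\Pr(e\in\beta_{uv})\le d^{-1-c}$.
- **(R3)** $\sum_{uv}\Pr(e\in\beta_{uv})\le C$.
- **(R4)** $\sum_{uv}\Pr(e\in\beta_{uv},\ x\in\beta_{uv})\le d^{-c}$ if $x\notin e$.

**Theorem 2.** *For all $\ell,C,c>0$ there is $d_0$ such that every connected $(\ell,C,c)$-routable $d$-regular graph with $d\ge d_0$ has a Hamilton decomposition.*

The criterion also applies to sparse pseudorandom graphs.

**Corollary 3.** *Fix $\varepsilon>0$ and let $N$ be large. Let $G$ be a connected $d$-regular graph on $N$ vertices with $d\ge N^\varepsilon$, whose eigenvalues other than $\pm d$ have modulus at most $d^{1-\varepsilon}$. Then $G$ has a Hamilton decomposition.*

**Outline.** Regard each future Hamilton cycle as a colour. We split the vertices into classes, and for each colour we prescribe paths covering a few classes, called its *zone*. These paths carry switches. A switch exchanges two colours on a short cycle, merging two cycles of one colour while preserving the cycle structure of the other. The remaining edges then only need to be split into acyclic regular digraphs, which is a flow problem.

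Merging cycles by local exchanges is the strategy of [12]. Reserving a robustly decomposable subgraph, and forcing all cycles through a few classes, are ideas from [8]. The shape of the switch resembles the path absorbers of [11]. Section 3 gives a local version of Karger's cut sampling [7], using a mistake-bound argument in the style of Herbster and Pontil [6].

## 2. Preliminaries

In Sections 2–7, $G=(V,E)$ is connected, $d$-regular and $(\ell,C,c)$-routable, with $c\le1$ and $d$ large. Implicit constants depend only on $\ell,C,c$. Put $L=\lceil\log^2d\rceil$. The symbol $\delta$ denotes a quantity at most $d^{-\Omega(1)}$, which may change between occurrences.

### Flows

The double cover $\tilde G$ has vertex set $\tilde V=V^+\cup V^-$ and an arc from $u^+$ to $v^-$ for each ordered adjacent pair $uv$. We identify this arc with the orientation $u\to v$ of the edge. Walks in $\tilde G$ ignore directions. "Edge-disjoint" always refers to the underlying edges of $G$.

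A *flow* is a real function on arcs, and its *divergence* is outflow minus inflow. A set of arcs is identified with its indicator flow. A walk defines a unit flow from its start to its end.

For $U\subseteq\tilde V$, put $\chi_U=1_{U\cap V^+}-1_{U\cap V^-}$. Thus $F$ is $r$-regular on $U$ exactly when $\operatorname{div}F=r\chi_U$. The arcs leaving and entering $Y$ form $\partial^+Y$ and $\partial^-Y$, with union $\partial Y$.

Let $P$ be the operator averaging over neighbours in $\tilde G$. Define
$$\|\xi\|_*=d\cdot\min\{\|\phi\|_\infty:\operatorname{div}\phi=\xi\},$$
with value $\infty$ if there is no such flow. Sending $(\xi(y)-\xi(y'))/d$ along each arc $yy'$ gives the second inequality below. The third follows from the first two.
$$\|\xi\|_\infty\le\|\xi\|_*,\qquad \|\xi-P\xi\|_*\le2\|\xi\|_\infty,\qquad\|P\xi\|_*\le3\|\xi\|_*.\tag{1}$$

For edges $uv,f$ and a set $F\subseteq E$, put
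$$\lambda(uv,f)=\Pr(f\in\beta_{uv})+\Pr(f\in\beta_{vu}),\qquad\Lambda(F)=\max_f\sum_{e\in F}\lambda(e,f).$$
For a set of arcs, $\Lambda$ refers to the underlying edges.

Let $\Theta$ be the linear map replacing the unit flow on $u^+v^-$ by the mean flow of $\beta_{uv}$, lifted to start in $V^-$. Then $\operatorname{div}\Theta\phi=P\operatorname{div}\phi$. So if $\phi$ is supported on orientations of edges of $F$,
$$\|P\operatorname{div}\phi\|_*\le d\|\Theta\phi\|_\infty\le d\,\Lambda(F)\|\phi\|_\infty.\tag{2}$$
Call $F$ *$\tau$-thin* if every such flow satisfies $\|\operatorname{div}\phi\|_*\le\tau\|\phi\|_\infty$. By (1) and (2),
$$F\text{ is }\bigl(2\Delta(F)+d\Lambda(F)\bigr)\text{-thin}.\tag{3}$$

### Standard tools

We use König's edge-colouring theorem, the Lovász local lemma, standard concentration inequalities, and the following three results.

- **Hoffman's circulation theorem.** Let $a\le b$ be integer functions on arcs, and let $\xi$ be an integer function on vertices with sum zero. If $\xi(Y)\le b(\partial^+Y)-a(\partial^-Y)$ for all $Y$, then some integer flow between $a$ and $b$ has divergence $\xi$.
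- **Sekanina [16].** The vertices of a connected graph have a cyclic order in which consecutive vertices are at distance at most 3.
- **Haxell [5].** If a graph of maximum degree $\Delta\ge1$ is partitioned into sets of size at least $2\Delta$, then some independent set meets every part.

If $X$ is a sum of independent variables with values in $[0,b]$, then $\mathbb Ee^{X/b}\le e^{2\mathbb EX/b}$, so
$$\Pr(X>2\mathbb EX+Lb)\le e^{-L}.\tag{4}$$

A family of conditions on independent variables is *local* if each condition involves $d^{O(1)}$ variables and each variable occurs in $d^{O(1)}$ conditions. If each fails with probability $d^{-\omega(1)}$, the local lemma makes them all hold simultaneously. Apart from the cut conditions in Lemma 4, all our families are local: each condition concerns a ball of bounded radius, and there are $d^{O(1)}$ conditions per ball.

## 3. Rounding

A subgraph $H\subseteq\tilde G$ has *resistance at most $\rho$* if for each arc $e$ of $H$ there is a random walk in $H$ from its tail to its head, of length at most $\ell+2$, whose mean flow $\theta_e$ satisfies $\|\theta_e\|_2^2\le\rho$.

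The graph $\tilde G$ has resistance $O(1/d)$. Indeed, step from $u^+$ to the start of $\beta_{uv}$, follow this route, and step to $v^-$. By (R2), each arc is traversed $O(1/d)$ times in expectation.

**Lemma 4.** *Let $0<\eta\le1/10$. For $d^{O(1)}$ indices $i$, let $H_i\subseteq\tilde G$ have resistance at most $\rho_i\in[1/d,1]$. Let $x_i$ be a flow on $H_i$ with integer divergence and all values at least $L\rho_i/\eta^2$. For $e\in E$, let $x(e)$ be the sum of all $x_i$ over both orientations of $e$, and assume $(1+\eta)x(e)\le1$.*

*Then there are spanning subgraphs $F_i\subseteq H_i$, together using each edge of $G$ at most once, with $\operatorname{div}F_i=\operatorname{div}x_i$ and the following properties.*

*(a) For every $Y$ and either sign, $|F_i\cap\partial^\pm Y|\ge x_i(\partial^\pm Y)-2\eta x_i(\partial Y)$. In particular, $F_i$ has the same components as $H_i$.*

*(b) Let $W$ be the set of unused edges. For every $f:E\to[0,\infty)$ in a prescribed local family,*
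$$f(F_i)\le3\sum_{e\in H_i}f(e)x_i(e)+L\|f\|_\infty,$$
$$f(W)\le2\sum_{e\in E}f(e)\bigl(1-(1-\eta)x(e)\bigr)+L\|f\|_\infty.$$

*Proof.* **Counting.** Fix $H=H_i$ and $\rho=\rho_i$. Call two arcs *close* if their distance in $H$ is at most $\ell+2$. Each arc is close to at most $D=d^{O(1)}$ arcs. Split each cut $\partial Y$ of $H$ into *clusters*, its components under closeness. Encode a cluster $K$ by the function $\omega$ equal to $\pm1$ on $K^\pm=K\cap\partial^\pm Y$ and zero elsewhere.

A closed walk of length at most $\ell+3$ meets at most one cluster of a given cut, so $\omega$ sums to zero around it. Hence
$$\omega(e)=\langle\omega,\theta_e\rangle\quad\text{for every arc }e\text{ of }H.$$
In particular, $\rho|K|\ge1$.

We claim that at most $d^{O(\rho b)}$ signed clusters of size $b$ contain a given arc. Explore such a cluster from that arc by querying, in a fixed order, the arcs close to those already found in $K$. This takes at most $bD$ queries.

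Maintain a vector $g$, initially zero. Before querying $e$, guess that $\omega(e)$ is the element of $\{0,\pm1\}$ nearest to $\langle g,\theta_e\rangle$. After a wrong guess, project $g$ orthogonally onto the hyperplane $\langle\cdot,\theta_e\rangle=\omega(e)$. This hyperplane contains $\omega$, so $\|\omega-g\|_2^2$ drops by at least $1/(4\rho)$. There are therefore at most $4\rho b$ wrong guesses. Their times and correct answers determine $\omega$, so the number of clusters is at most
$$\sum_{j\le4\rho b}\binom{bD}{j}2^j=d^{O(\rho b)}.$$

**Sampling.** Independently for each edge of $G$, assign at most one of its orientations to at most one index. Do this so that an arc $e$ enters $\overline F_i$ with probability $(1+\eta)x_i(e)$, and enters a subset $\underline F_i\subseteq\overline F_i$ with probability $(1-\eta)x_i(e)$.

For each cluster $K$ of $H_i$, require the four numbers $|\underline F_i\cap K^\pm|$ and $|\overline F_i\cap K^\pm|$ to be within $\eta x_i(K)/2$ of their means. If $|K|=b$, this fails with probability at most $8e^{-L\rho_ib/20}$. Give this bad event weight $e^{-L\rho_ib/40}$.

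Also require the bound in (4) for $f(\overline F_i)$, and for the $f$-weight of the edges in no $\underline F_i$. Give these bad events weight $e^{-L/2}$.

By the claim, the events involving any one variable have total weight $d^{-\omega(1)}$. A cluster event involves at most $b$ variables, and $\rho_i\ge1/d$. So the asymmetric local lemma applies.

Summing over the clusters of a cut gives
$$|\overline F_i\cap\partial^+Y|-|\underline F_i\cap\partial^-Y|\ge x_i(\partial^+Y)-x_i(\partial^-Y).$$
Hoffman's theorem gives $\underline F_i\subseteq F_i\subseteq\overline F_i$ with the required divergence. Properties (a) and (b) follow from these inclusions. ∎

We take $\eta=1/10$ unless stated otherwise.

## 4. Labels

Fix a prime $p$ with $L^{40}\le p\le L^{O(1)}$. The $Q=p^3$ elements of $\mathbb F_p^3$ are called *labels*. Powers of $Q$ can be absorbed into $\delta$.

We will partition $V$ into *classes* $V_a$, one for each label, and a small set $V_*$. For a set $S$ of labels, write $V_S=\bigcup_{a\in S}V_a$. Let $H_{ab}=\tilde G[V_a^+\cup V_b^-]$.

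For $a\ne b$, define $\beta^{ab}_{uv}$ as follows. Choose $u'\in N(u)\cap V_a$ and $v'\in N(v)\cap V_b$ uniformly and independently. Then condition the route of $(u',u,v,v')$ to have labels $a,b,a,\dots,b$.

**Lemma 5.** *There is a partition with classes of equal size and $|V_*|<2Q$ that has the following properties.*

- **(L1)** *Each vertex has $(1\pm\delta)d/Q$ neighbours in each class.*
- **(L2)** *The interior of each $\beta_w$ has any given label sequence with probability $(1\pm\delta)Q^{1-\ell_w}$.*
- **(L3)** *For $a\ne b$, all $a',b'$ and every edge $e$, we have $\Pr(e\in\beta^{ab}_{uv})\le\delta/d$, and*
$$\sum_{uv}\Pr(e\in\beta^{ab}_{uv})=O(Q^2),\qquad\sum_{uv:\,u\in V_{a'},\,v\in V_{b'}}\Pr(e\in\beta^{ab}_{uv},\ u,v\notin\beta^{ab}_{uv})=O(1).$$
- **(L4)** *$\Lambda(H_{ab})=O(Q^{-2})$ for all $a,b$.*
- **(L5)** *$\|P\xi\|_*\le\delta$ for $\xi=\chi_{V_*^+\cup V_*^-}$, and for every $\xi=\chi_{V(H_{ab})}-\frac Qd\operatorname{div}H_{ab}$.*

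*Proof.* Apply Lemma 4 to the constant flow $L^2/d$ on $\tilde G$, with the functions $\lambda(\cdot,f)$. We obtain an $L^2$-regular graph $T$ with the same components as $\tilde G$ and with $\Lambda(T)=O(L^2/d)$.

By Sekanina's theorem, the plus vertices of each component can be listed so that consecutive vertices are joined by walks in $T$ of length at most 6. Each arc lies on $L^{O(1)}$ of these walks. There is one list if $G$ is not bipartite, and there are two lists of equal length otherwise.

Move fewer than $Q$ final vertices of each list into $V_*$, making its length divisible by $Q$. Put $M=d^{c/10}$. Cut the lists into intervals, called *blocks*, whose sizes are multiples of $Q$ between $M$ and $3M$. Label the blocks independently and uniformly, using every label equally often in each block.

**Concentration.** Let $\mu$ be a measure of total mass $|\mu|=O(1)$ on $j$-tuples of distinct vertices, where $j=O(1)$. Suppose that the tuples containing any one vertex have mass $O(d^{-c})$, and prescribe labels for each tuple. The mass of correctly labelled tuples has mean $Q^{-j}|\mu|+O(1/M)$. Each block influences it by $O(Md^{-c})$, and the influences sum to $O(1)$. By McDiarmid's inequality, it equals $Q^{-j}|\mu|\pm\delta$ except with probability $\exp(-d^{\Omega(1)})$.

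This gives (L1) and, by (R1), also (L2). The first bound in (L3) then follows from (R2).

For the sums in (L3), treat each route length $j$ separately. Passing from $\beta_{uv}$ to $\beta^{ab}_{uv}$ multiplies the probability of a correctly labelled route by at most $2Q^{j+1}$. Such a route has distinct ends. Apply concentration to its $j-1$ vertices outside $e$, using (R3) and (R4). For the second sum, add $u,v$ to the tuple, which (R2) permits.

Applying concentration to the pairs $uv$ alone gives (L4). Treating the two directions of traversal of an arc separately, it also gives
$$\left\|\Theta\left(\tfrac Qd\,1_{H_{ab}}-\tfrac1{Qd}\,1_{\tilde G}\right)\right\|_\infty\le\delta/d.\tag{5}$$

**Balance.** Each component of $\tilde G$ contains equally many vertices of $V_*^+$ and $V_*^-$. Pair them up by shortest paths. A shortest path has $O(1)$ edges in any ball of bounded radius. So by (R2), its image under $\Theta$ has supremum norm $O(d^{-1-c})$. This proves the first part of (L5).

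Along the walk following the $j$th vertex of a list, send the sum of $1_{V_a}-1/Q$ over the first $j$ vertices. Do the same for $V_b$ with plus and minus interchanged, and subtract. The resulting flow $\psi$ satisfies
$$\operatorname{div}\psi=\chi_{V(H_{ab})}-Q^{-1}\bigl(\chi_{\tilde V}-\chi_{V_*^+\cup V_*^-}\bigr).$$

The partial sums vanish at the ends of blocks. Thus each value of $\Theta\psi$ is a sum of independent block contributions of mean zero. These have absolute bounds that are each $O(M^2d^{-1-c})$ and that sum to at most $ML^{O(1)}/d$. By Hoeffding's inequality, the value has modulus at most $d^{-1-c/4}$ except with probability $\exp(-d^{\Omega(1)})$. Together with (5), this proves (L5).

All the conditions used are local, so they can hold simultaneously. ∎

Fix this partition, and put
$$[\xi]=\|\xi\|_\infty+Q\|P\xi\|_*.$$
By (1), $[\xi]\le4Q\|\xi\|_*$. For $a\ne b$, say that $H\subseteq\tilde G$ has *core* $H_{ab}$ if it contains $H_{ab}$ and every arc between $V(H)$ and $V(H_{ab})$.

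**Lemma 6.** *If $H$ has a core, then it has resistance $O(Q/d)$. If moreover $H$ meets $k$ classes, then every $\xi$ supported on $V(H)$ with $[\xi]<\infty$ is the divergence of a flow on $H$ of supremum norm $O(k[\xi]Q/d)$.*

*Proof.* For $y\in\tilde V$, let $\nu_y$ be the uniform distribution on its neighbours in the core. For adjacent $y,y'$, the appropriate lift of $\beta^{ab}$ or $\beta^{ba}$ is a random walk $\gamma_{yy'}$ in the core, with independent ends distributed as $\nu_y$ and $\nu_{y'}$.

If $yy'$ is an arc of $H$, extend this walk by a first step from $y$ and a last step to $y'$. Every arc is traversed $O(Q/d)$ times in expectation. This proves the resistance bound.

For the second claim, first let each vertex $y$ outside the core send $\xi(y)$ evenly to its core neighbours. This flow has supremum norm $O(\|\xi\|_\infty Q/d)$. Its support has maximum degree $O(kd/Q)$ and $\Lambda=O(kQ^{-2})$, since the edges at $V_*$ contribute only $\delta$ to $\Lambda$. By (2), subtracting its divergence changes $[\xi]$ by $O(k\|\xi\|_\infty)$. It therefore suffices to prove the bound $O([\xi]Q/d)$ when $\xi$ is supported on the core.

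From each core vertex $y_0$, take two uniform steps $y_0y_1y_2$ in $\tilde G$. Send the mass $\xi(y_0)$ along $\gamma_{y_1y_2}$, conditioned to start at $y_0$. The mean flow moves $\xi$ to $\sum_y(P^2\xi)(y)\nu_y$. By (L1) and (L3), its absolute value on an arc $e$ is at most
$$\frac{2\|\xi\|_\infty}{Qd}\sum_{yy'}\Pr(e\in\gamma_{yy'})=O(\|\xi\|_\infty Q/d).$$

By (1), $P^2\xi$ is the divergence of a flow on $\tilde G$ of supremum norm at most $3\|P\xi\|_*/d$. Replace each arc $yy'$ in that flow by the mean flow of $\gamma_{yy'}$. The result has divergence $\sum_y(P^2\xi)(y)\nu_y$ and supremum norm $O(Q^2\|P\xi\|_*/d)$. Add the two flows. ∎

In particular, two vertices of $H_{ab}$ that are connected in $\tilde G$ are connected in $H_{ab}$.

For $a\ne b$, obtain $H^*_{ab}$ from $H_{ab}$ by adding $V_*^+\cup V_*^-$, all arcs from $V_a$ to $V_*$, and all arcs from $V_*$ to $V_b$. We call $H_{ab}$ and $H^*_{ab}$ *pieces* with label pair $ab$. Both have core $H_{ab}$.

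**Lemma 7.** *Every piece $H$ carries a flow $x_H$ with all values $(1\pm\delta)Q/d$ and with $\operatorname{div}x_H=\chi_{V(H)}$.*

*Proof.* Start with the constant flow $Q/d$. Its divergence error $\xi$ satisfies $[\xi]\le\delta$. This follows from (L1) and (L5), together with (2) for the arcs at $V_*$. Correct the error by Lemma 6. ∎

## 5. Zones and switches

A pair of distinct labels has *type $j$* if they first differ in coordinate $j$. Let $\Gamma$ be the group of invertible affine maps of $\mathbb F_p^3$ with lower triangular linear part. It is transitive on labels and on the ordered pairs of each type.

Put $m=L^{17}$. Among the labels $(0,0,\cdot)$, choose pairwise disjoint triples $S_0,\dots,S_3$ and pairs $R_1,\dots,R_m$. Among the nonzero labels $(0,\cdot,0)$, choose disjoint triples $A_1,\dots,A_{m+1}$. These $z=5m+15$ labels, with this structure, form the *base zone*. A *zone* is any image of it under $\Gamma$. Its *entry* labels are $S_0$, and its *exit* labels are $A_{m+1}$.

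A *path system* for a zone $Z$ is a partition of $V_Z$ into directed paths, whose initial vertices form $V_{S_0}$ and whose final vertices form $V_{A_{m+1}}$. The vertices of $\tilde G$ untouched by its arcs form the *domain* $U_Z$, which depends only on $Z$.

A *closure* is a perfect matching of $U_Z$ whose arcs contain no directed cycle of $G$. A path system and an edge-disjoint closure form a 2-factor in which every cycle meets $V_{S_0}$.

**Lemma 8.** *Assign zones to at most $d$ colours. Suppose that every zone used has at least two colours, and that any two distinct labels lie together in the zones of at most $d/(QL^4)$ colours.*

*Then there are edge-disjoint path systems, one for each colour, with the following property. If any $r$ colours are given closures, edge-disjoint from each other and from all the path systems, then these closures and all the path systems together contain $r$ edge-disjoint Hamilton cycles.*

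*A path system uses no edge inside a class, and no edge between its entry and exit classes.*

*Proof.* **Step 1: guides.** For each zone, take three pieces forming a directed triangle on $S_0$. Take nine more pieces matching the labels of $S_{j-1}$ to those of $S_j$ for $j=1,2,3$. Apply Lemma 4 to their flows $L^2x_H$, and let $T\subseteq G$ be the union of the resulting graphs.

The graph $T$ has maximum degree at most $3L^2$. By (L3) and Lemma 4(b), we may require
$$\sum_{uv\in T}\Pr(e\in\beta^{ab}_{uv})=O(L^2Q/d)\quad\text{whenever }\{a,b\}=R_j.\tag{6}$$
These routes automatically avoid $u$ and $v$, whose labels are outside $R_j$.

The graph $T[V_{S_0}]$ is connected, by Lemma 4(a) and the remark after Lemma 6. If $G$ is bipartite, the triangle joins the six half-classes in a hexagon. Order $V_{S_0}$ cyclically by Sekanina's theorem, and let $s'$ denote the successor of $s$. Perfect matchings in the other nine graphs give disjoint paths $s=s_0,s_1,s_2,s_3$, one for each $s\in V_{S_0}$. The edges of $T$ serve only as guides.

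**Step 2: gadgets.** Order the colours of each zone cyclically, and let $i'$ follow $i$. For each colour $i$ and each $s\in V_{S_0}$ we will build a *gadget*. It contains a cycle with vertices $v_h$, $h\in\mathbb Z_{2q}$, for some odd $q\ge3$. It consists of three *strands*:
$$\begin{aligned}
\text{colour }i:&\quad s_0\sim v_0v_1\sim s_1,\\
\text{colour }i:&\quad s'_1\sim v_{-1}v_{-2}\sim v_2v_3\sim\cdots\sim v_{q-1}v_q\sim s'_2,\\
\text{colour }i':&\quad s_2\sim v_0v_{-1}\sim v_1v_2\sim v_{-2}v_{-3}\sim\cdots\sim v_{1-q}v_q\sim s_3.
\end{aligned}$$
Each $\sim$ is a *connector*, a path with new interior vertices. Connectors between cycle vertices always join $v_h$ to $v_{-h}$.

*Switching* the gadget exchanges the two colours on its cycle. The strand of colour $i'$ remains a path with the same ends and the same vertex set. The two paths of colour $i$ now join $s_0$ to $s'_1$ and $s_1$ to $s'_2$.

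**Step 3: random gadgets.** Choose $j\in[m]$ uniformly, and write $R_j=\{b_0,b_1\}$. Form the cycle from two copies of $\beta^{b_1b_0}_{s_0s_1}$ that have the same ends $v_0,v_q$ and are independent given these ends.

The *guide* of the gadget consists of this cycle, the edge $s_0v_0$, the path $s_0s_1s_2s_3$, and a walk $s_0\dots s'_0s'_1s'_2$ in $T$ of length at most 5. Regard these as glued only at $s_0$ and $v_0$. The guide is then bipartite, and we give $s_0$ parity 0.

For each connector, take a path $y_0\dots y_k$ in the guide between its ends. For each $y_h$, of parity $\epsilon$, choose a uniform neighbour $\hat y_h$ with label $b_{1-\epsilon}$. Join $\hat y_{h-1}$ to $\hat y_h$ by the route of $(\hat y_{h-1},y_{h-1},y_h,\hat y_h)$, conditioned to alternate between the two labels. Add the edges $y_0\hat y_0$ and $\hat y_ky_k$.

A gadget has bounded size. By (R1), (L1) and (L2), its vertices are distinct with probability $1-\delta$, and we condition on this. Labels alternate in the interior of each strand. The ends of a strand have opposite parity, so it has an even number of interior vertices. All gadget edges have type 3.

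We now bound the expected number of uses of a fixed edge by the gadgets involving a fixed colour. Suppose first that they all choose the same $j$.

- Uses as $s_0v_0$ or as a cycle edge contribute $O(L^2Q/d)$, by (L1) and (6).
- Consequently each vertex lies on $O(L^2)$ of the cycles in expectation. So end edges of connectors contribute $O(L^2Q/d)$.
- Each edge of $T$ occurs in $O(L^{10})$ guides. By (6), routes along these edges contribute $O(L^{12}Q/d)$.
- The other guide edges lie between $O(1)$ pairs of classes, and each occurs $O(L^2Q/d)$ times in expectation. By the last bound in (L3), routes along them contribute $O(L^2Q/d)$.

The random choice of $j$ divides these bounds by $m$. Thus, per colour, the expected numbers of uses are
$$O(L^{-5}Q/d)\text{ for each edge},\qquad O(L^{-5})\text{ for each vertex of each }V_{R_j}.\tag{7}$$

**Step 4: disjoint gadgets.** Sample $L^2$ independent candidates for every gadget. By (4), (7) and the hypothesis on label pairs, we may require that each edge lies in at most $2L$ candidates. We may also require that, for each colour, each vertex lies in at most $2L$ candidates involving that colour as an interior vertex of a strand.

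Fix a colour and an index $j$. Let $B$ be the set of vertices of $V_{R_j}$ in candidates involving this colour, and let $F$ be the set of their edges inside $V_{R_j}$. We also require
$$|N(v)\cap B|=O\!\left(\frac d{QL^3}\right)\ \text{for all }v,\qquad\Lambda(F)=O\!\left(\frac1{QdL^3}\right),\qquad\Lambda\bigl(E(B,V_{A_j\cup A_{j+1}})\bigr)=O\!\left(\frac1{Q^2L^3}\right).\tag{8}$$
The relevant sums have expectations of these orders, by (7), (L1) and (L4). One candidate contributes $O(1)$, $O(d^{-1-c})$ and $O(d^{-c})$ to them, respectively. So (4) and the local lemma give all the requirements.

Two candidates *conflict* if they share an edge, or if they share both a colour and an interior vertex. Each candidate has $O(L)$ conflicts. Haxell's theorem selects one candidate per gadget without conflicts. In each colour, the strands now form disjoint paths through $s_0,s_1,s_2,s_3$, one for each $s$.

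**Step 5: covering the rest of the zone.** Fix a colour and $j\in[m]$. Now let $B\subseteq V_{R_j}$ be the set of vertices on strands of this colour. It has a perfect matching $F$ consisting of strand edges, and (8) holds for these sets.

Add up the flows $x_H$ with coefficient $1/9$ for pieces from $A_j$ to $A_{j+1}$, and coefficient $1/3$ for pieces from $A_j$ to $R_j$ or from $R_j$ to $A_{j+1}$. This gives a fractional perfect matching $x$.

Delete $B^+\cup B^-$, leaving a graph $H$ and a restricted flow $x'$. Any piece from $A_j$ to $A_{j+1}$ is a core of $H$. The error is
$$\xi=\chi_{V(H)}-\operatorname{div}x'=\operatorname{div}(x-x')-\chi_{B^+\cup B^-}.$$
The function $\chi_{B^+\cup B^-}$ is the divergence of the two orientations of $F$. So (2) and (8) give $[\xi]=O(L^{-3})$. Lemma 6 corrects $x'$ to a fractional perfect matching of $H$ with values between $Q/(10d)$ and $Q/d$.

Also take the fractional perfect matching from $S_3$ to $A_1$ with coefficient $1/3$ on each of its nine pieces.

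Multiply all these flows, for all colours, by $L^2$. Their total weight on any edge is $O(L^{-2})$. Lemma 4 gives edge-disjoint $L^2$-regular bipartite graphs, and we take a perfect matching from each. These edges have type 2, so they avoid the gadgets. Together with the strands, they form the path systems.

**Step 6: merging.** Each colour $i$ with a closure forms a 2-factor. While some unswitched gadget $(i,s)$ has its two strands of colour $i$ on different cycles, switch it. This merges those two cycles and preserves the vertex sets of the cycles of all other colours.

Vertices on a common cycle are never separated. At the end, every $s\in V_{S_0}$ lies on the same cycle as $s'$. Every cycle meets $V_{S_0}$, so colour $i$ is a Hamilton cycle. ∎

A *wiring* of a zone $Z$ consists of three disjoint sequences, each from an exit label to an entry label. Their interior terms must together comprise all labels outside $Z$ and the symbol $*$. Consecutive labels $a,b$ give the piece $H_{ab}$, and the triple $a,*,b$ gives $H^*_{ab}$.

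The vertex sets of these pieces partition $U_Z$. If we choose an $r$-regular spanning subgraph of each piece, their union has no directed cycle. By König's theorem it splits into $r$ closures.

## 6. Covering almost all edges

**Lemma 9.** *Let $d$ be even, and let $t$ be an integer with $d/L^{O(1)}\le t\le d/L^{40}$. Then $G$ has $d/2-t$ edge-disjoint Hamilton cycles such that the remaining graph is $O(t)$-thin.*

*Proof.* Choose a prime $p\in[2d/t,4d/t]$ and apply Lemma 5.

The base zone $Z$ has a wiring in which every piece has a label pair of type 1. To see this, list the labels with nonzero first coordinate so that this coordinate cycles through $1,\dots,p-1$. Cut the list into three long intervals. Insert $*$ and the remaining labels outside $Z$ into distinct interior gaps, and attach the exit and entry labels.

Distribute $d/2-t$ colours as evenly as possible among the elements $\gamma\in\Gamma$. Let $\gamma$ receive $r_\gamma=(1\pm\delta)(d/2-t)/|\Gamma|$ colours, with zone $\gamma Z$. Every orbit of ordered pairs of distinct labels has size at least $Q(p-1)$. So any pair lies in the zones of $O(dz^2/(Qp))\le d/(QL^4)$ colours. Take path systems from Lemma 8.

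For each $\gamma$ and each piece $H$ of the image of our wiring under $\gamma$, take the flow $r_\gamma x_H$. A wiring has $Q-z+3$ pieces. By transitivity, the total weight on an edge of type 1 is
$$(1\pm\delta)\left(1-\frac{2t}d\right)\frac{Q-z+3}{Q-p^2}.$$
On an edge between $V_*$ and a class it is $(1\pm\delta)(1-2t/d)$. All other edges have weight zero. Since $4/p\le2t/d\le8/p$, the nonzero weights lie between $1-O(1/p)$ and $1-2/p$.

Apply Lemma 4 with $\eta=1/p$ and the functions $\lambda(\cdot,f)$. The resulting graphs avoid the path systems, whose edges have types 2 and 3. They supply closures for all colours, so Lemma 8 gives the Hamilton cycles. By counting edges, these cycles use all the closures.

The remaining graph $J$ is $2t$-regular. By (L4), the edges of weight zero have $\Lambda=O(1/p)$. So Lemma 4(b) gives $\Lambda(J)=O(1/p)=O(t/d)$. Now apply (3). ∎

## 7. Absorbing the remainder

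In this section, take $p\in[L^{40},2L^{40}]$ and $t=\lfloor d/Q^{30}\rfloor$.

**Lemma 10.** *There is a spanning subgraph $G_0\subseteq G$, regular of even degree $o(d)$, such that:*

1. *$G_0$ is Hamiltonian;*
2. *every route $\beta_w$ avoids $E(G_0)$ with probability at least $1/2$;*
3. *$G_0\cup J$ has a Hamilton decomposition for every spanning $2t$-regular $Qt$-thin graph $J\subseteq G-E(G_0)$.*

*Proof.* **Groups.** Take three disjoint zones $Z_1,Z_2,Z_3$. A pair of labels in the same one of these zones is *reserved*, unless it consists of an exit label and an entry label.

Order the labels and $*$ so that zone labels are at least ten places apart, all exit labels precede $*$, and all entry labels follow $*$. Order the vertices accordingly, breaking ties arbitrarily.

There will be six *groups* of colours. Groups $2j-1$ and $2j$ have zone $Z_j$. Write $U_g$ for the domain of group $g$. An arc is *admissible* for $g$ if both its ends lie in $U_g$ and one of the following holds:

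- it has an end in the zone of $g$;
- it is decreasing and $g$ is odd;
- it is increasing and $g$ is even.

Admissible arcs for one group contain no directed cycle. Every arc misses one of the three zones, so it is admissible for some group.

**Exchange graphs.** For $g\le5$, put $U'_g=U_g$, except that $U'_4=U_4\cap U_5$. Fix an exit label $a$ and an entry label $b$ of group $g$. Let $\Sigma_g$ consist of all arcs within $U'_g$ that meet $V_a^+\cup V_b^-$. It has core $H_{ab}$. It is an arc-disjoint union of $H^*_{ab}$ and $O(Q)$ unstarred pieces, none with a reserved pair.

We claim that each of these pieces lies in a wiring for $g$, and in a wiring for some later group $g'$, using only admissible arcs and unreserved pairs.

For odd $g$, take $g'=g+1$. For even $g$, the piece lies in the domain of a later zone, and we choose the group of that zone with the correct direction. For $H^*_{ab}$, this uses $a<*<b$.

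To build either wiring, extend the labels of the piece to a sequence from an exit to an entry label, adding a first or last term if needed. Put all remaining interior symbols into the second sequence in monotone order. Let the third sequence go directly from exit to entry. The spacing of the zone labels prevents reserved pairs. This proves the claim.

**Construction.** Put $t_g=tQ^{4g}$ for $0\le g\le5$. For every $1\le g\le5$ and every piece $H$ of $\Sigma_g$, give each of $g$ and $g'$ its wiring with multiplicity $t_g$, together with $t_g$ colours.

Give $t$ extra colours to each of groups 1 and 3. Also take, with multiplicity $t$, a collection of pieces whose vertex sets partition $U_1\cap U_3$. To obtain it, pair exit and entry labels within $Z_1$ and within $Z_2$. Join five of these six pairs directly, and join the sixth through all symbols outside $Z_1\cup Z_2$ in order. Call this collection the *bridge*.

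Let $r_g$ be the number of colours of group $g$, and let $r=\sum_g r_g=O(d/Q^9)$. Apply Lemma 8 to these colours. Apply Lemma 4 to all pieces of the wirings and of the bridge, multiplying each $x_H$ by its multiplicity. The total weight on any edge is $O(Q^{-8})$. No reserved pair occurs, so the rounded pieces avoid the path systems.

Let $G_0$ be the union of the path systems and the rounded pieces. Each wiring, with its path systems, contributes its multiplicity to every indegree and outdegree. The bridge and the $2t$ extra path systems together contribute $t$. So all indegrees and outdegrees in $G_0$ equal $r-t$.

One closure from one wiring gives property 1, by Lemma 8.

In Lemma 4(b), we use the functions $\lambda(\cdot,f)$ and $e\mapsto\Pr(e\in\beta_w)$. By (L4) and (3), the first family makes each rounded piece of multiplicity $h$ be $O(h)$-thin. By (R1), the second makes every route meet the rounded pieces with probability $o(1)$. By (L2), a route has an interior vertex in a zone with probability $o(1)$. This proves property 2.

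**Absorption.** Give $J$ an Eulerian orientation. Assign each arc of $J$ and of the bridge to a group for which it is admissible. Let $D_g$ consist of the arcs so assigned to $g$ and the rounded pieces of its wirings. Put
$$\xi_g=r_g\chi_{U_g}-\operatorname{div}D_g.$$
All indegrees and outdegrees in $G_0\cup J$ equal $r$, so $\sum_g\xi_g=0$.

The wirings contribute no error. Summing the flows $x_H$ over one wiring shows that $\|\chi_{U_g}\|_*\le2Q$. Since $J$ and the bridge are $O(Qt)$-thin, initially $\|\xi_g\|_*=O(Qt)$.

For $g=1,\dots,5$ in turn, we make $\xi_g$ zero by exchanging arcs with later groups. Each piece $H$ of $\Sigma_g$ has two designated $t_g$-regular subgraphs, $F_H\subseteq D_g$ and $F'_H\subseteq D_{g'}$. Step $g$ moves only arcs of these subgraphs, so it changes each error by $O(Qt_g)$ in norm. Thus, just before step $g$,
$$\|\xi_g\|_*=O(Qt_{g-1}).$$
Moreover, $\xi_g$ is supported on $U'_g$. For $g=4$ this follows from $\xi_4=-\xi_5-\xi_6$.

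By Lemma 6, $\xi_g$ is the divergence of a flow on $\Sigma_g$ of supremum norm $O(Q^4t_{g-1}/d)\le t_gQ/(2d)$. By Lemma 4(a), every $Y$ therefore satisfies
$$\xi_g(Y)\le\frac{t_gQ}{2d}\,|\Sigma_g\cap\partial Y|\le\sum_H\bigl(|F'_H\cap\partial^+Y|+|F_H\cap\partial^-Y|\bigr).$$

Hoffman's theorem gives a flow with divergence $\xi_g$, taking values in $\{0,1\}$ on the $F'_H$ and in $\{-1,0\}$ on the $F_H$. Move the arcs of value $1$ into $D_g$, and move those of value $-1$ to the corresponding later groups. This makes $\xi_g=0$ and preserves admissibility.

After five steps all six errors vanish. Each $D_g$ is then acyclic and $r_g$-regular on $U_g$, so it splits into $r_g$ closures. Lemma 8 gives $r$ edge-disjoint Hamilton cycles in the $2r$-regular graph $G_0\cup J$. ∎

**Proof of Theorem 2.** Let $G'$ be a regular spanning subgraph of $G$ containing $G-E(G_0)$. Conditioning routes to lie in $G'$ shows that it is $(\ell,8C,c/2)$-routable. It is connected, since the route of $(v,u,v,u)$ joins the ends of any edge $uv$ of $G$.

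If $d$ is odd, then $|V|$ is even, and a Hamilton cycle of $G_0$ contains a perfect matching. Deleting it reduces the theorem to even degree, with new constants.

For even $d$, take $G_0$ and $t$ from Lemma 10. Apply Lemma 9 to $G-E(G_0)$ with this $t$, using a fresh prime and a fresh partition. The remaining graph $J$ is $2t$-regular and $O(t)$-thin in $G-E(G_0)$, hence also in $G$. Property 3 of Lemma 10 completes the decomposition. ∎

## 8. Constructing routes

It suffices to give, for each $w$, a random walk and a *good event* of probability at least $1/2$ on which its vertices are distinct as required. We may check (R1)–(R4) after intersecting with the good event, since conditioning costs a factor of at most 2. Constant factors are absorbed by changing $C$ and $c$.

**Proof of Theorem 1.** First consider $K(n,k)$. Put $s=n-2k$, $N=\binom nk$ and $d=\binom{k+s}s>n/2$.

Our constructions commute with permutations of $[n]$, which act transitively on the $Nd$ oriented edges. A sum over $uv$ in (R3) or (R4) is $Nd$ times a probability for uniformly random $w$. So (R3) holds by symmetry, with $C=2\ell$.

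Call a vertex *generic* for an oriented edge if its orbit under the stabilizer of that edge has size $d^{\Omega(1)}$. By symmetry again, (R4) follows from:

**(G)** For uniformly random $w$, with probability $1-d^{-\Omega(1)}$, every vertex of the route is generic for every edge of the route not containing it.

**Case 1: $s\le k/100$.** This includes the odd graphs. For $w=(A_0,A_1,A_2,A_3)$, choose independent uniform $s$-sets
$$X\subseteq A_0\cap A_2,\qquad Y\subseteq A_1\cap A_3.$$
Each has at least $\binom{k-s}s\ge d^{0.9}$ possible values, since $d/\binom{k-s}s\le1.03^s$ and $d\ge100^s$. Put $A'_i=A_i\triangle(X\cup Y)$, and take the route
$$A_0,\quad[n]\setminus(A_0\cup Y),\quad A'_0,\quad A'_1,\quad A'_2,\quad A'_3,\quad[n]\setminus(A_3\cup X),\quad A_3.$$
If $A_0=A_2$ or $A_1=A_3$, omit $A'_1$ and $A'_2$.

Vertices $B,B'$ at different positions of equal parity satisfy $|B\setminus B'|\le3s$. Their intersections with $X$ and $Y$ show that $|B\setminus B'|\ge s$, except for the pairs $A'_0,A'_2$ and $A'_1,A'_3$. Vertices at positions of opposite parity are nearly disjoint. So the route is a path.

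Given $w$, the vertex in any interior position determines $X$ or $Y$. This proves (R1). Given $A_1,A_2$, the first edge determines $A_0,Y$, the last determines $A_3,X$, and each other edge determines $X,Y$. So each edge has probability $O(d^{-1.8})$, proving (R2).

For uniform $w$, both $|A_0\setminus A_2|$ and $|A_1\setminus A_3|$ are at least $s/2$, except with probability at most $2\cdot2^s(s/k)^{s/2}=d^{-\Omega(1)}$. Suppose this holds. Take an edge of the route and a vertex $B'$ outside it, and let $B$ be the end of the edge with the same parity as $B'$. Permuting $B$ gives at least
$$\binom k{|B\setminus B'|}\ge(k/s)^{s/2}\ge d^{1/4}$$
images of $B'$. This proves (G).

**Case 2: $s\ge8k$.** Take the route $u',Y_1,Y_2,v'$, where $Y_1,Y_2$ are uniformly random disjoint $k$-sets outside $u'\cup v'$. Given the other, each has at least
$$\binom{n-3k}k\ge(3/4)^kd\ge d^{0.8}$$
possible values. This proves (R1) and (R2). For uniform $w$, any three positions take prescribed values with probability at most $N^{-1}d^{-1.6}$. This proves (R4).

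**Case 3: $k/100<s<8k$.** Here $d=e^{\Theta(k)}$. Choose a uniformly random oriented edge $ZZ'$.

Randomly order $u'\setminus Z$ and $Z\setminus u'$, and exchange them in 400 nearly equal batches. This gives $k$-sets $u'=X_0,X_1,\dots,X_{400}=Z$. Each batch has size at most $s/2$, so consecutive sets have $e^{\Omega(k)}$ common neighbours. Insert a uniform common neighbour $Y_i$ between $X_{i-1}$ and $X_i$. Join $v'$ to $Z'$ in the same way. Together with $ZZ'$, these two halves form a walk of length 1601.

Call a random set *spread* if each value has probability $e^{-\Omega(k)}$. Call two sets *far* if their symmetric difference has size at least $\epsilon k$, for a sufficiently small constant $\epsilon>0$. A spread set is far from any fixed set except with probability $e^{-\Omega(k)}$. The statements that follow hold up to exceptions of this probability.

Both $|u'\setminus Z|$ and $|v'\setminus Z'|$ are at least $k/4$. So the $X_i$ within one half are pairwise far. Each intermediate $X_i$ is spread given $w,Z,Z'$ and the other half. Each $Y_i$ is spread given all other vertices, and $Z,Z'$ are uniform. Thus, for fixed $w$, all pairs of vertices are far, except possibly $u',v'$. For uniform $w$, that pair is far too. This gives distinctness and (R1).

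An edge splits $[n]$ into three parts: its two ends and the rest. A set far from all eight unions of these parts has an orbit of size at least $2^{\epsilon k/3}$, so it is generic.

Consider an edge $XY_i$ of the route and another vertex. That vertex is far from $\emptyset$, $[n]$ and $[n]\setminus X$ by size, and from $X$ as just shown. It is far from the other four unions because they are spread given all vertices except $Y_i$. For the edge $ZZ'$ and uniform $w$, every other vertex is spread given $Z,Z'$. This proves (G).

Condition (R2) is immediate for the first, middle and last edges. For every other edge $e$ of the first half, include in the good event that $u'$ is generic for $e$. The argument above gives this for each fixed $w$. The law of this half is invariant under the stabilizer of $u'$. The orbit of $e$ under that stabilizer is $d$ times as large as the orbit of $u'$ under the stabilizer of $e$. So it has size $d^{1+\Omega(1)}$. The second half is symmetric, which proves (R2).

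Thus all large Kneser graphs are routable with absolute constants.

Finally, $H(n,k)$ is the bipartite double cover of $K(n,k)$, and it is connected. Lift the routes. The only new case in (R4) occurs when $x$ is the other lift of an end of $e$. That end must then equal both $u'$ and $v'$ in $K(n,k)$, and (R1) bounds the total contribution by $O(d^{-c})$. Theorem 2 now applies to both families. ∎

**Proof of Corollary 3.** Let $W$ be the transition matrix of $G$, and put $h=\lceil2/\varepsilon^2\rceil$. For $j\ge1$, all entries of $W^j$ are at most $1/d$. For $j\ge h$, the eigenvalue bound makes every entry not excluded by bipartiteness $\Theta(1/N)$.

Fix an odd $\ell\ge3h$, and let $\beta_w$ be a uniform walk of length $\ell$ from $u'$ to $v'$. Splitting it at one or two positions leaves a segment of length at least $h$. Hence an interior position takes a given value, or repeats another position, with probability $O(1/d)$. This gives the good event and (R1).

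The probability that step $i$ of $\beta_{uv}$ is $xy$ is
$$O(N/d)\,W^i(u,x)\,W^{\ell+1-i}(y,v)=O(d^{-2}),$$
which gives (R2). Summing over $uv$ gives $O(N)W^{\ell+2}(y,x)=O(1)$, which is (R3). Prescribing one more vertex $z$ gives $O(1)$ terms of the form $O(N)W^j(y,z)W^{\ell+2-j}(z,x)$, with both exponents positive. Each is $O(1/d)$, which gives (R4). Apply Theorem 2. ∎
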